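# Dimension-free growth at the cost of Gaussian elimination: an LU-factorization with pooled pivots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We introduce a Pooled LU-factorization (**PoolLU**), in which each pivot is collected from a small pool of rows by a reflection. For every $\epsilon$ it factors any $n\times n$ matrix deterministically in $(\frac23+O(\epsilon))n^3+O(n^2\log\frac1\epsilon)$ flops. Its growth factor is $\exp(O(\log^2\frac1\epsilon))$, independent of $n$. Both bounds also hold in floating point arithmetic. Linear systems can therefore be solved with the backward error bound of Householder QR, up to a constant depending on $\epsilon$, at essentially half its cost. The proof rests on a volume inequality which shows that only a small fraction of the steps need to be fully orthogonal.

## 1 Introduction

Dense linear systems are usually solved by one of two factorizations. Householder QR is backward stable for every matrix and takes $\frac43n^3$ flops. Gaussian elimination with partial pivoting takes $\frac23n^3$ flops and is the default in practice, although its intermediate matrices can grow exponentially. Stronger pivoting rules, LU-QR hybrids and random conditioners all try to obtain the guarantee of the first method at the price of the second.

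The following definitions cover both methods. We write $\|Y\|_{1,2}$ for the largest Euclidean norm of a column of $Y$. Throughout, the nonzero columns of $A$ have been scaled by powers of two so that their norms lie in $[\frac14,1]$.

**Definition 1.1** [elimination]. A *$\rho$-elimination of $A$ with error $e$* consists of matrices $Y_0=A,Y_1,Y_2,\dots$, with $Y_k$ of size $(n-k)\times n$, distinct column indices $c_1,c_2,\dots$, and relations
$$Y_{k-1}+E_k=g_kr_k^T+J_kY_k \tag{1}$$
such that

- $(w_k\;\;J_k)$ is an orthogonal matrix, for a vector $w_k$ with $w_k^Tg_k=1$;
- $\|g_k\|_2\le\rho$ and $\sum_k\|E_k\|_{1,2}\le e$;
- columns $c_1,\dots,c_k$ of $Y_k$ vanish, and $r_k[c_i]=0$ for $i<k$.

The numbers $p_k=|r_k[c_k]|$ are its *pivots*.

**Definition 1.2** [growth factor]. The *growth factor* of an elimination is $\max_k\|Y_k\|_{1,2}$.

The rows $r_k^T$ form a triangular factor up to a column permutation, and the $E_k$ hold the rounding errors. For ordinary Gaussian elimination, Definition 1.2 agrees with Wilkinson's growth factor of the scaled matrix to within a factor $O(\sqrt n)$.

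This paper has two goals. The first is to show that a growth factor independent of $n$ costs only an arbitrarily small fraction more than LU. The second is to show that this bound, and the operation count, survive rounding.

Our starting point is the generalized LU-factorization **GLU** of Demmel, Grigori and Rusciano [4], whose leading block may be rectangular. Their paper shows that Haar conditioners give polynomial growth, notes that these cost as much as QR, and asks for a fast remedy that is sound for all matrices. We obtain such a remedy from rectangular pivots, with no randomness.

The rest of the introduction describes the approach, states the bounds, discusses related work and fixes notation.

### 1.1 Unifying Approach

A step of **PoolLU** on an $m\times m$ trailing matrix reflects the $s$ largest entries of the pivot column into one entry. It then removes the other $m-s$ entries by Gaussian elimination. The choice $s=1$ is partial pivoting, and $s=m$ is Householder QR.

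When $s$ is a small fraction of $m$, the step costs almost the same as an LU step, and the pivot is a constant fraction of the norm of its column. A column can still grow by a constant factor at each step, so pooling alone only gives an exponential bound.

The additional ingredient is that the product of the pivots is $|\det A|$, however the steps are chosen. Compared with QR, a cheap step makes its pivot smaller by at most a constant factor. A step on a column that has grown makes its pivot much larger. Steps of the second kind are therefore rare, and we can afford to make them QR steps, which cause no further growth.

| Method | Flops | Worst-case growth |
|---|---|---|
| Partial pivoting [16] | $\frac23n^3$ | $2^{\Theta(n)}$ |
| Complete or rook pivoting [6, 14, 16] | $\frac23n^3$, plus the search | $n^{\Theta(\log n)}$ |
| Block LU_PRRP, panel width $\epsilon n$ [10] | $(\frac23+O(\epsilon))n^3$ | $n^{O(1/\epsilon)}$ |
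| Haar conditioners [4] | at least the cost of QR | $n^{O(1)}$, randomized |
| Householder QR | $\frac43n^3$ | $1$ |
| **PoolLU** (Theorem 5.3) | $(\frac23+O(\epsilon))n^3$ | $\exp(O(\log^2\frac1\epsilon))$ |

*Table 1: Leading-order cost and growth bounds. Bounds from the literature are quoted up to a factor $O(\sqrt n)$.*

### 1.2 Detailed Bounds

Our main results are Theorems 5.3 and 5.4. They have the following consequences for every real $n\times n$ matrix.

- For $0<\epsilon\le\frac12$, the growth factor is $\exp(O(\log^2\frac1\epsilon))$ and the cost is $\frac23n^3+O(\epsilon n^3+n^2\log\frac1\epsilon)$. Comparisons are included in this count.
- For fixed $\epsilon$, the computed solution of $Ax=b$ has columnwise relative backward error $O(n^2\mathbf u)$, where $\mathbf u$ is the unit roundoff. This is the form of the standard bound for Householder QR [7, Theorem 19.5].
- With $(\frac23+o(1))n^3$ operations, the growth factor can be held below any prescribed function that tends to infinity, once $n$ is large.
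- For fixed $\delta>0$, growth $O(n^\delta)$ needs an overhead of only $n^3\exp(-\Omega(\sqrt{\log n}))$.

The results have three limits. They concern conventional $O(n^3)$ elimination, since Strassen-type multiplication already makes QR asymptotically cheaper [3]. They use reflections as well as permutations, which is unavoidable for bounded growth (Remark 3.2). Finally, the constants in Theorem 5.3 are large. Corollary 4.4 gives a simpler variant with small constants and a worse dependence on $\epsilon$.

### 1.3 Related Work

Wilkinson [16] bounded the growth of complete pivoting by applying Hadamard's inequality to products of pivots. Foster [6] adapted this to rook pivoting, and Proposition 4.3 is a version of his argument. Shah and Urschel [14] proved that the worst case for both rules is quasi-polynomial. They also proved that a row permutation with polynomial growth always exists. For Gaussian inputs, partial pivoting rarely has growth much above $\sqrt n$ [15]. Our concern is the worst case.

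The closest algorithms are the LU-QR hybrids of Faverge et al. [5] and LU_PRRP of Khabou, Demmel, Grigori and Gu [10]. The hybrids take a QR step when a robustness test fails, and aim to take as few as possible. Theorem 5.3 gives a test for which the number is provably small on every input. LU_PRRP has block growth at most $(1+\tau b)^{n/b}$ for $O(n^2b)$ extra flops, where $b$ is the panel width and $\tau$ a constant. This bound is superpolynomial once the overhead is $o(n^3)$. We know of no earlier deterministic conventional elimination with $(\frac23+o(1))n^3$ operations and even polynomial growth.

Random conditioners go back to Parker [13]. We do not address the question about fast ensembles as it is literally posed in [4].

Several of our ingredients are borrowed. Monitoring growth and switching to a safer step is due to Businger [2]. Pivoting on column norms in LU appears in Melgaard and Gu [11]. Updating the norms lazily follows Minoux [12]. Lemma 5.2 is a one-sided form of the stopping-time argument of John and Nirenberg [9].

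### 1.4 Notations

- $A$ is real and $n\times n$. Column $j$ of $Y$ is $Y[:,j]$, and entry $j$ of $r$ is $r[j]$.
- A column is *active* until it is used as a pivot column. Only active columns are operated on.
- $\operatorname{vol}(X)=\sqrt{\det X^TX}$. It is the product of the distances from each column to the span of the earlier ones, so it is at most the product of the column norms (Hadamard's inequality).
- We use the standard model of floating point arithmetic, without underflow or overflow. Exact arithmetic is the case $\mathbf u=0$.
- $\operatorname{est}(y)$ is a number in $[\|y\|_2,2\|y\|_2]$ obtained in $O(n)$ flops, for instance $\frac32$ times the computed norm.

## 2 Pooled LU-factorization

Let $Y$ have $m$ rows and $m$ active columns. Let $y=Y[:,c]$ be an active column, and let $1\le s\le m$. The *pool* consists of the $s$ rows in which $y$ is largest in magnitude. Let the permutation $P$ move the pool to the top, so that
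$$PY=\begin{pmatrix}Y_{\rm in}\\ Y_{\rm out}\end{pmatrix},\qquad Py=\begin{pmatrix}y_{\rm in}\\ y_{\rm out}\end{pmatrix}.$$
Let $H$ be the Householder reflection with $Hy_{\rm in}=\pm\|y_{\rm in}\|_2e_1$. The *pooled step* computes
$$HY_{\rm in}=\begin{pmatrix}r^T\\ Z\end{pmatrix},\qquad \ell=\frac{y_{\rm out}}{r[c]},\qquad Y'=\begin{pmatrix}Z\\ Y_{\rm out}-\ell r^T\end{pmatrix}. \tag{2}$$
If $y=0$ we take $H=I$ and $\ell=0$. Column $c$ of $Y'$ vanishes. We call $r$ the *pivot row*, and the pivot is $p=|r[c]|=\|y_{\rm in}\|_2$. A step with $s=m$ is called a *QR step*.

The pool is found with $O(m)$ comparisons [1]. The whole step takes $2m^2+2sm+O(m)$ flops, and the pivot row alone takes $2sm+O(m)$.

**Lemma 2.1.** *In exact arithmetic $Y=gr^T+JY'$, where $(w\;\;J)$ is orthogonal, $w^Tg=1$ and $\|g\|_2\le\sqrt{m/s}$. Moreover $p\ge\sqrt{s/m}\,\|y\|_2$, and no column norm increases by more than a factor $\sqrt{m/s}$. In a QR step, $g=w$.*

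*Proof.* Set $W=(w\;\;J)=P^T\operatorname{diag}(H,I)$, and let $\bar\ell$ be $\ell$ preceded by $s-1$ zeros. Then (2) says
$$W^TY=\begin{pmatrix}1\\ \bar\ell\end{pmatrix}r^T+\begin{pmatrix}0\\ Y'\end{pmatrix},$$
so we may take $g=w+J\bar\ell$. The pool holds the $s$ largest entries of $y$, which gives $\|y_{\rm in}\|_2^2\ge\frac sm\|y\|_2^2$. Hence $\|g\|_2^2=1+\|\ell\|_2^2\le m/s$. Finally $Y'=(-\bar\ell\;\;I)W^TY$, and $\|(-\bar\ell\;\;I)\|_2\le\|g\|_2$. ∎

For rounding errors we use the standard analysis of a reflection [7, Lemmas 19.1 and 19.2]. If $H$ is the exact $s\times s$ reflection determined by a stored vector, then its computed application to $x$ equals $H(x+\Delta x)$ with $\|\Delta x\|_2=O(s\mathbf u)\|x\|_2$. As usual, the eliminated entries of the pivot column are set to zero.

**Lemma 2.2.** *There is an absolute constant $c_0\ge4$ with the following property. Suppose $c_0n\mathbf u\le1$ and $s\ge m/f$, and put $\rho=2\sqrt f$. Then the computed step satisfies:*

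*(a) $Y+E=gr^T+JY'$, where $(w\;\;J)$ is orthogonal, $w^Tg=1$, $\|g\|_2\le\rho$, and*
$$\|E[:,j]\|_2\le c_0n\rho\mathbf u\,\|Y[:,j]\|_2\quad\text{for every } j.$$
*In a QR step $g=w$, so that $\|Y'[:,j]\|_2\le\|Y[:,j]\|_2+\|E[:,j]\|_2$.*

*(b) $\|y\|_2/\rho\le p\le2\|y\|_2$.*

*(c) The pivot that would be computed for another active column $j$, with the same $s$, is at least $|r[j]|/2$.*

*Proof.* Define $W$ from the exact reflection and $g$ from the computed multipliers. The computed $r$ and $Z$ are exact for a perturbation of $Y_{\rm in}$ of columnwise relative size $O(n\mathbf u)$. In particular
$$p=(1+O(n\mathbf u))\|y_{\rm in}\|_2,\qquad |r[j]|\le(1+O(n\mathbf u))\|Y_{\rm in}[:,j]\|_2 .$$
When $c_0$ is large enough, the first relation gives (b) and $\|g\|_2\le\rho$.

Forming $\ell$ and $Y_{\rm out}-\ell r^T$ commits an error of norm $O(\mathbf u)(\|Y[:,j]\|_2+\|\ell\|_2|r[j]|)$ in column $j$. This gives (a).

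The part of column $j$ in its own pool has norm at least $\|Y_{\rm in}[:,j]\|_2$. Together with the two displayed relations, this gives (c). ∎

It remains to choose the columns and the pool sizes. The algorithm works in batches of $q$ steps. It measures all columns at the start of a batch, and remeasures a column only when that column is about to be used.

---

**Algorithm 1.** $\textbf{PoolLU}(A,d,f)$ computes an elimination of $A$.

**Input:** $A\in\mathbb R^{n\times n}$, integers $d\ge1$ and $f\ge4^d$.

**Output:** the pools, reflections, multipliers and pivot rows of $n$ steps.

1. Set $\rho=2\sqrt f$, $q=4^d$, $K=\rho^{36d+6}$ and $Y=A$.
2. Start a batch. Set $\nu_j=\operatorname{est}(Y[:,j])$ for every active $j$. The batch is a *QR batch* if $\max_j\nu_j>K$, and a *pooled batch* otherwise.
3. Let $c$ be an active column with the largest $\nu_c$. If $\nu_c>1$ and $\operatorname{est}(Y[:,c])<\nu_c/\rho$, set $\nu_c=\operatorname{est}(Y[:,c])$ and repeat this line.
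4. Let $m$ be the number of rows of $Y$. Set $s=m$ in a QR batch, and $s=\lceil m/f\rceil$ in a pooled batch. Compute the pivot row $r$ of column $c$.
5. In a pooled batch, while $\|r\|_\infty>\rho\max(|r[c]|,1)$, replace $c$ by an index maximizing $|r[j]|$ and compute the pivot row $r$ of the new column.
6. Complete the step (2) and replace $Y$ by $Y'$. Stop if no rows remain. Otherwise go to line 2 if the batch has made $q$ steps, and to line 3 if it has not.

---

We will use repeatedly that $\rho\ge2^{d+1}\ge4$.

## 3 Relationship to other Approaches

The pooled step contains several familiar procedures.

**Proposition 3.1.** *Up to signs and permutations, the pooled step with $s=1$ is a step of partial pivoting, and with $s=m$ it is a step of Householder QR. For general $s$ and $y\ne0$, block the permuted active matrix so that $Y_{11}=y_{\rm in}$ is $s\times1$. Then the rows of $Y'$ outside the pool form the generalized Schur complement of [4],*
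$$\mathscr S(Y_{11})=Y_{22}-Y_{21}Y_{11}^+Y_{12},$$
*and $Z$ represents $(I-Y_{11}Y_{11}^+)Y_{12}$ in an orthonormal basis.*

*Proof.* For $s=1$ we have $H=\pm1$, and for $s=m$ there are no multipliers. In general the first row of $H$ is $y_{\rm in}^T/r[c]$. Hence $\ell r^T=y_{\rm out}\,y_{\rm in}^TY_{\rm in}/\|y_{\rm in}\|_2^2$, which gives the formula. The other rows of $H$ are an orthonormal basis of the complement of $y_{\rm in}$. ∎

Line 3 of Algorithm 1 is an approximate form of column-norm pivoting, and line 5 is a form of threshold rook pivoting. They play different roles below. Line 3 makes growth of high rank rare, and line 5 makes all growth slow.

**Remark 3.2.** Permutations alone cannot give bounded growth [8]. Let $A$ be the orthogonal sine transform, whose entries have magnitude at most $\sqrt{2/(n+1)}$. Under any row and column order, the last pivot is the reciprocal of the magnitude of an entry of $A^{-1}=A^T$. It is therefore at least $\sqrt{(n+1)/2}$.

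## 4 Volume Bounds

In this section we fix an arbitrary $\rho$-elimination with error $e$. For $a\le b$, put $J_{a,b}=J_{a+1}\cdots J_b$. This matrix has orthonormal columns, and $J_{a,a}=I$.

**Lemma 4.1.** *Fix $a<b$ and put $\tilde g_k=J_{a,k-1}g_k$ for $a<k\le b$. Then $\|\tilde g_k\|_2\le\rho$, and*
$$Y_a+E_{a,b}=\sum_{k=a+1}^b\tilde g_kr_k^T+J_{a,b}Y_b,\qquad \|E_{a,b}\|_{1,2}\le e. \tag{3}$$
*Moreover, every nonempty subset of the vectors $\tilde g_k$ has volume at least $1$.*

*Proof.* Multiply (1) by $J_{a,k-1}$ and sum over $k$. This gives (3) with $E_{a,b}=\sum_kJ_{a,k-1}E_k$.

Next put $\tilde w_k=J_{a,k-1}w_k$. Since $w_i^TJ_i=0$, we have $\tilde w_i^T\tilde w_k=\tilde w_i^T\tilde g_k=0$ for $i<k$. Also $\tilde w_k^T\tilde g_k=1$.

For a set $T$ of steps, collect these vectors in order as the columns of $\tilde W_T$ and $\tilde G_T$. Then $\tilde W_T$ has orthonormal columns, and $\tilde W_T^T\tilde G_T$ is unit lower triangular. Therefore $\operatorname{vol}(\tilde G_T)\ge|\det\tilde W_T^T\tilde G_T|=1$. ∎

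The next proposition is the basic reason that the algorithm is cheap. Few columns that were once small can become large pivots, whatever happens at the other steps.

**Proposition 4.2.** *Let $h>0$ and $T\subseteq\{a+1,\dots,b\}$. Suppose that for every $k\in T$ there is a time $t$ with $a\le t<k$ and $\|Y_t[:,c_k]\|_2\le h$. Then*
$$\prod_{k\in T}\frac{\rho\,p_k}{h+e}\le\rho^{\,b-a}.$$

*Proof.* Let $\delta_k$ be the distance from $\tilde g_k$ to the span of $\tilde g_{a+1},\dots,\tilde g_{k-1}$. By Lemma 4.1, $\delta_k\le\rho$ and $\prod_{k=a+1}^b\delta_k\ge1$.

Take $k\in T$ and its time $t$. Apply (3) from $t$ to $k$, multiply by $J_{a,t}$, and read off column $c_k$. Since $Y_k[:,c_k]=0$,
$$J_{a,t}(Y_t+E_{t,k})[:,c_k]=\sum_{i=t+1}^k\tilde g_i\,r_i[c_k].$$
The left side has norm at most $h+e$. The right side is at distance $p_k\delta_k$ from the span of $\tilde g_{a+1},\dots,\tilde g_{k-1}$. Thus $p_k\delta_k\le h+e$, and
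$$\prod_{k\in T}\frac{\rho\,p_k}{h+e}\le\prod_{k\in T}\frac{\rho}{\delta_k}\le\prod_{k=a+1}^b\frac{\rho}{\delta_k}\le\rho^{\,b-a}.\qquad∎$$

We also need to know that growth takes time. The following bound depends on the number of steps but not on the size of the matrix.

**Proposition 4.3.** *Suppose $\rho\ge2$, $e\le1$ and $b-a\le2^i$ for an integer $i\ge1$. Suppose also that*
$$\|r_k\|_\infty\le\rho\max(p_k,1)\quad\text{for } a<k\le b. \tag{4}$$
*Then, with $B=2^{i+1}\rho^2$,*
$$\|Y_b\|_{1,2}\le B^{2i+1}\max(1,\|Y_a\|_{1,2}).$$

*Proof.* Put $h_0=\max(1,\|Y_a\|_{1,2})$. For $h\ge h_0$, let $T(h)$ be the set of steps $a<k\le b$ with $p_k>h$. Suppose $T=T(h)$ is nonempty. For $j\in T$, column $c_j$ of (3) gives
$$\sum_{k\in T}\tilde g_k\,r_k[c_j]=(Y_a+E_{a,b})[:,c_j]-\sum_{k\notin T}\tilde g_k\,r_k[c_j].$$
By (4), the right side has norm at most $2h+2^i\rho^2h\le Bh$.

The left sides are the columns of $\tilde G_TR_T$, where $R_T=(r_k[c_j])_{k,j\in T}$ is upper triangular. Lemma 4.1 and Hadamard's inequality give
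$$\prod_{k\in T}p_k\le\operatorname{vol}(\tilde G_TR_T)\le(Bh)^{|T|}.$$
Every factor on the left exceeds $h$, so fewer than half of them exceed $B^2h$. That is, $|T(B^2h)|<|T(h)|/2$.

Since $|T(h_0)|\le2^i$, it follows that $T(B^{2i}h_0)$ is empty. Now (3) and (4) give
$$\|Y_b\|_{1,2}\le2h_0+2^i\rho^2B^{2i}h_0\le B^{2i+1}h_0.\qquad∎$$

Proposition 4.2 already gives dimension-free growth for a very simple procedure.

**Corollary 4.4.** *Fix $f>1$, $K>1$ and an integer $q\ge1$. In exact arithmetic, repeat the following until the matrix is exhausted:*

- *Compute all column norms.*
- *If one exceeds $K$, apply a QR step to that column.*
- *Otherwise apply $q$ pooled steps with $s=\lceil m/f\rceil$, to any active columns.*

*The growth factor is at most $Kf^{q/2}$, and the number of flops is at most*
$$\Bigl(1+\frac1f+\frac1q+2\theta\Bigr)\frac23n^3+O(n^2),\qquad\theta=\frac{\log f}{\log f+2\log K}.$$

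*Proof.* The growth bound follows from Lemma 2.1, since each group of pooled steps starts from column norms at most $K$.

Let $T$ be the set of steps among the first $k$ that were taken because a norm exceeded $K$. Their pivots exceed $K$. Proposition 4.2 with $\rho=\sqrt f$, $e=0$, $h=1$ and $a=t=0$ gives $(\rho K)^{|T|}\le\rho^k$. Hence $|T|\le\theta k$.

Every step costs $2m^2+O(m)$, and a pooled step adds $2m^2/f$. A QR step adds $2m^2$, and the norm computation before it adds another $2m^2$. The remaining norm computations cost $2m^2$ each, and at most $k/q+1$ of them precede step $k$. Since $m^2$ decreases with $k$, summation by parts gives the stated total. ∎

For example, $f=4$, $q=10$ and $K=2^9$ give growth at most $2^{19}$ for every $n$, at no more than $1.55$ times the leading cost of LU. For overhead $\epsilon$, the corollary gives growth $\exp(O(\epsilon^{-1}\log\epsilon^{-1}))$. The next section improves this exponentially.

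## 5 Application to the Growth Factor

We now analyze Algorithm 1 as it runs in floating point arithmetic. Put
$$F=\rho^{30d+5},\qquad\Gamma=\rho KF=\rho^{66d+12},$$
and assume
$$c_0n^2\rho\,\Gamma\,\mathbf u\le1. \tag{5}$$

Line 5 enforces (4) in every pooled batch. Apply Proposition 4.3 with $i=3d$, noting that $2^{3d+1}\rho^2\le\rho^5$. As long as the accumulated error is at most $1$, we obtain
$$\|Y_b\|_{1,2}\le F\max(1,\|Y_a\|_{1,2}) \tag{6}$$
whenever $b-a\le8^d$ and steps $a+1,\dots,b$ lie in pooled batches.

**Lemma 5.1.** *Algorithm 1 produces a $\rho$-elimination with growth factor at most $\Gamma$ and error $e\le c_0n^2\rho\Gamma\mathbf u\le1$. Line 3 lowers each $\nu_j$ only $O(d)$ times per batch, and line 5 changes the column only $O(d)$ times per step.*

*Proof.* Suppose inductively that $\|Y_i\|_{1,2}\le\Gamma$ for all $i<k$.

We first check the loops. Each $\nu_j$ starts the batch at most $2\Gamma$. It is lowered only while it exceeds $1$, and each time by more than a factor $\rho$. By Lemma 2.2(c), each change in line 5 replaces the pivot $p$ by one exceeding
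$$\tfrac\rho2\max(p,1)\ge\sqrt\rho\,\max(p,1).$$
By Lemma 2.2(b), no pivot exceeds $2\Gamma$. Both counts are therefore $O(\log_\rho\Gamma)=O(d)$, and step $k$ is completed.

By Lemma 2.2(a), the first $k$ steps have total error at most $c_0n^2\rho\Gamma\mathbf u\le1$.

If step $k$ lies in a pooled batch, that batch started with column norms at most $K$. Then (6) gives $\|Y_k\|_{1,2}\le KF$.

Otherwise step $k$ lies in a run of QR batches. This run started either from $A$ or from the end of a pooled batch, so it started with column norms at most $KF$. QR steps increase norms only through rounding errors, so $\|Y_k\|_{1,2}\le KF+1\le\Gamma$. ∎

The main task is to count the QR batches. Define the *level* of batch $t$ by
$$\mu_t=\max\bigl(1,\max_j\nu_j\bigr),$$
evaluated over the columns still active at the end of the batch. Set $\mu_0=1$. The last batch leaves no active columns and has level $1$, so every batch of level above $1$ contains exactly $q$ steps.

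The level has two properties.

**(L1)** Every column still active after batch $t\ge1$ had norm at most $\mu_t$ in some $Y_i$ with $(t-1)q\le i<tq$. This holds because $\nu_j$ is an upper estimate of the norm at the time it was measured.

**(L2)** If $\mu_t>1$, then every pivot of batch $t$ is at least $\mu_t/(2\rho^2)$. To see this, note that the largest $\nu_j$ never increases within a batch. Thus line 3 always accepts a column with $\nu_c\ge\mu_t>1$, and this column has norm at least $\mu_t/(2\rho)$. Lemma 2.2(b) bounds its pivot from below, and line 5 can only increase the pivot.

**Lemma 5.2.** *For every integer $i\ge0$, at most $2^{-i}n/q$ batches have level above $\rho^{6i}$.*

*Proof.* The case $i=0$ holds because these batches contain $q$ steps each. It then suffices to show, for $h\ge1$, that at most half of the batches with level above $h$ have level above $\rho^6h$.

Consider a maximal run $\alpha+1,\dots,\beta$ of consecutive batches with level above $h$. By maximality, $\mu_\alpha\le h$. Suppose $L$ batches of the run have level above $\rho^6h$, and let $T$ be the set of their $Lq$ steps.

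Put $a=\max(\alpha-1,0)q$ and $b=\beta q$, so that $b-a\le2(\beta-\alpha)q$. For $k\in T$, column $c_k$ had norm at most $h$ at some time in $[a,\alpha q]$. For $\alpha\ge1$ this is (L1), and for $\alpha=0$ it is the scaling of $A$. Hence Proposition 4.2 applies.

By (L2), $p_k>\rho^4h/2$ for $k\in T$. Since $h+e\le2h$,
$$\frac{\rho\,p_k}{h+e}\ge\frac{\rho^5}{4}\ge\rho^4.$$
We conclude that $\rho^{4Lq}\le\rho^{2(\beta-\alpha)q}$, that is, $L\le(\beta-\alpha)/2$. Summing over the runs completes the proof. ∎

The following is our main result.

**Theorem 5.3.** *Let $d\ge1$ and $f\ge4^d$ be integers, put $\rho=2\sqrt f$, and assume (5), which is automatic in exact arithmetic. For every $n\times n$ matrix $A$, the elimination computed by $\textbf{PoolLU}(A,d,f)$ has the following properties.*

1. *Its growth factor is at most $\rho^{66d+12}$.*
2. *At most $2^{1-d}n$ of its steps lie in QR batches.*
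3. *It uses at most $\frac23n^3+O(2^{-d}n^3+dn^2)$ flops and comparisons, with an absolute implied constant.*

*In particular, for $0<\epsilon\le\frac12$ take $d=\lceil\log_2\frac1\epsilon\rceil$ and $f=4^d$. The cost is then $\frac23n^3+O(\epsilon n^3+n^2\log\frac1\epsilon)$, and the growth factor is at most*
$$2^{(d+1)(66d+12)}=\exp\bigl(O(\log^2\tfrac1\epsilon)\bigr).$$

*Proof.* The first claim is Lemma 5.1.

For the second, call a batch *high* if its level exceeds $\rho^{6d}$, and *low* otherwise. By Lemma 5.2 there are at most $2^{-d}n/q$ high batches.

At the end of a low QR batch, all column norms are at most $\rho^{6d}+1\le2\rho^{6d}$. This follows from (L1), because the later steps of the batch increase norms only through rounding errors. The same bound holds at the start of the algorithm.

We claim that the next $2^d$ batches after either of these moments, as far as they exist, are pooled. Indeed, suppose the first $i<2^d$ of them are pooled. They contain at most $8^d$ steps, so (6) bounds the column norms after them by $2\rho^{6d}F$. The estimates in line 2 are then at most $4\rho^{6d}F\le K$, and the next batch is pooled too.

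Every QR batch is therefore of one of two kinds.

- It is the first QR batch after a high QR batch. There are at most $2^{-d}n/q$ of these.
- It is immediately preceded by $2^d$ complete pooled batches. These groups of pooled batches are disjoint, so there are again at most $2^{-d}n/q$.

Each batch has at most $q$ steps, which proves the second claim.

For the third claim we add up the costs, using the loop counts of Lemma 5.1. There are at most $n/q+1$ batches, and one execution of line 3 takes $O(n)$ operations.

| Work | Operations |
|---|---|
| The $2m^2+O(m)$ common to all steps | $\frac23n^3+O(n^2)$ |
| Extra work in QR batches | $O(2^{-d}n^3)$ |
| Pools and pivot rows in pooled batches, $O(d)$ per step | $O(dn^3/f+dn^2)$ |
| Lines 2 and 3, $O(dn)$ measurements per batch | $O(dn^3/q+dn^2)$ |

Since $f\ge q=4^d$ and $d4^{-d}\le2^{-d}$, the total is as claimed. ∎

To solve $Ax=b$, we apply the stored steps to $b$ as if it were an extra column, which produces a vector $z$. We then solve the triangular system $r_k^Tx=z_k$, $1\le k\le n$, by back substitution. This takes $O(n^2)$ flops.

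**Theorem 5.4.** *Assume (5), and suppose no computed pivot is zero. Then the computed solution $\hat x$ satisfies*
$$(A+\Delta A)\hat x=b,\qquad\|\Delta A\|_{1,2}\le6c_0n^2\rho\,\Gamma\,\mathbf u .$$
*With $d$ and $f$ chosen from $\epsilon$ as in Theorem 5.3, this gives*
$$\|\Delta A[:,j]\|_2\le\exp\bigl(O(\log^2\tfrac1\epsilon)\bigr)\,n^2\mathbf u\,\|A[:,j]\|_2\quad\text{for every } j.$$

*Proof.* Put $\eta=c_0n^2\rho\mathbf u$, so that $e\le\eta\Gamma$ and $\eta\le\frac12$. Let $b_0=b,b_1,\dots$ be the computed trailing parts of the right-hand side, and let $M=\max_k\|b_k\|_2$. Lemma 2.2(a) applies to the extra column and gives
$$b_{k-1}+\Delta b_k=g_kz_k+J_kb_k,\qquad\sum_k\|\Delta b_k\|_2\le\eta M .$$

Back substitution gives $z_k=(r_k+\Delta r_k)^T\hat x$ with $|\Delta r_k|\le2n\mathbf u|r_k|$ entrywise [7, Theorem 8.5]. From (1) we have $r_k^T=w_k^T(Y_{k-1}+E_k)$, so $\|r_k\|_\infty\le2\Gamma$. Therefore
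$$\Bigl\|\sum_k\tilde g_k\,\Delta r_k^T\Bigr\|_{1,2}\le4n^2\rho\Gamma\mathbf u\le\eta\Gamma .$$

Unroll the recurrence for $b_k$ from any time $a$ to $n$, as in Lemma 4.1, and compare with (3). The result is
$$\|b_a-Y_a\hat x\|_2\le\eta M+2\eta\Gamma\|\hat x\|_1. \tag{7}$$
Since $\|Y_a\hat x\|_2\le\Gamma\|\hat x\|_1$, maximizing over $a$ gives $M\le\frac12M+2\Gamma\|\hat x\|_1$. Thus $M\le4\Gamma\|\hat x\|_1$. Taking $a=0$ in (7) now yields
$$\|b-A\hat x\|_2\le6\eta\Gamma\|\hat x\|_1 .$$

If $\hat x=0$, take $\Delta A=0$. Otherwise take $\Delta A=(b-A\hat x)\operatorname{sign}(\hat x)^T/\|\hat x\|_1$. A zero column would produce a zero pivot, so every column of $A$ has norm at least $\frac14$. This gives the relative bound. ∎

Scaling by powers of two is exact, so the columnwise relative bound also holds for the matrix before scaling. We close with three remarks.

**Remark 5.5.** The other statements of Section 1.2 follow by varying $d$ with $f=4^d$. If $d\to\infty$ slowly, the cost is $(\frac23+o(1))n^3$, and the growth bound tends to infinity as slowly as we please. If $d=\lceil c\sqrt{\log n}\,\rceil$ for a small $c=c(\delta)>0$, the growth is $O(n^\delta)$ and the overhead is $n^3\exp(-\Omega(\sqrt{\log n}))$.

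**Remark 5.6.** With $f=n\ge4^d$ every pool in a pooled batch is a single row. Algorithm 1 is then a pure LU-QR hybrid in the spirit of [5]. On every input it takes at most $2^{1-d}n$ QR steps and has growth $n^{O(d)}$. Thus the fraction of QR steps falls exponentially in the permitted exponent of growth.

**Remark 5.7.** Is there a deterministic conventional elimination with overhead $O(\epsilon n^3)$ and growth polynomial in $1/\epsilon$, for all $\epsilon\ge n^{-c}$ and some fixed $c>0$? This would give polynomial growth with overhead $O(n^{3-c})$. Our argument does not reach it, because it loses a power of $\rho$ at each of the $d$ halvings in Lemma 5.2.

## 6 Conclusion

The factor of two between LU and QR is not needed for worst-case stability. With rectangular pivots and a small fraction of orthogonal steps, **PoolLU** comes within any fixed fraction of the cost of LU, and its growth factor does not depend on the dimension. The procedure is deterministic, and its guarantees hold for the computed quantities.

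Besides Remark 5.7, it would be useful to reduce the constants and to find a blocked, communication-avoiding form of Algorithm 1.
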